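# Riemannian submersions from compact simple Lie groups: biquotient or positive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grove asked for the structure of Riemannian submersions from a compact Lie group with a bi-invariant metric. Kerin and Shankar showed that they need not be biquotient projections, even when the group is simple. We prove that for simple groups this can happen only when the base has positive sectional curvature: one zero-curvature plane at one point forces the submersion to be a biquotient projection. The analogous statements hold for Riemannian foliations of simple groups and for Riemannian submersions from simply connected irreducible compact symmetric spaces.

## 1. Introduction

Throughout, $G$ is a compact connected Lie group with simple Lie algebra $\mathfrak g$ and a bi-invariant metric. Submersions have connected fibers, and foliations are smooth and nonsingular. The group $G\times G$ acts isometrically on $G$ by $(u_1,u_2)\cdot q=u_1qu_2^{-1}$. A *biquotient projection* is the quotient map by a closed subgroup of $G\times G$ that acts freely, modulo the elements acting trivially.

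Submersions from compact Lie groups are the main source of nonnegatively curved manifolds, and Grove [G, Problem 5.4] asked for the structure of all of them. The main previous results are the following.

* Riemannian foliations with one-dimensional leaves are homogeneous (Munteanu [M]).
* Submersions with totally geodesic fibers are coset fibrations. This is due to Ranjan [R] under an additional hypothesis, and is the main theorem of Sperança's preprint [S], which builds on [MT].
* Every zero-curvature plane in the base exponentiates to a flat (Tapp [T]).
* The fibers have basic mean curvature, and the submersion is algebraic (Lin, Mendes and Radeschi [LMR]).
* There are Riemannian submersions that are not group quotients (Kerin and Shankar [KS]). Examples are $SO(16)\to S^8$, $SO(2n)\to S^{2n-2}$ for $n\ge4$, and $SU(2n)\to S^{4n-3}$ and $SU(2n)\to\mathbb{CP}^{2n-2}$ for $n\ge3$.

To my knowledge, no homogeneity theorem was known for fibers of dimension at least two that are not totally geodesic. Our main result makes no assumption on the fibers.

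**Theorem A.** *Let $\pi:G\to B$ be a Riemannian submersion. Then $B$ has positive sectional curvature, or $\pi$ is a biquotient projection.*

It follows from a statement about foliations whose leaves need not be closed.

**Theorem B.** *Let $\mathcal F$ be a Riemannian foliation of $G$. Suppose that at one point there is a plane orthogonal to the leaf on which the sectional curvature of $G$ vanishes. Then the leaves of $\mathcal F$ are the orbits of a connected Lie subgroup of $G\times G$ acting locally freely.*

**Corollary C.** *Let $M$ be a simply connected irreducible symmetric space of compact type, and let $M\to B$ be a Riemannian submersion. Then $B$ has positive sectional curvature, or the submersion is the quotient by a free isometric action of a compact Lie group.*

**Corollary D.** *Let $G_n$ be $SU(n)$, $Sp(n)$, or $SO(n)$ with $n\geq5$. Every Riemannian foliation of $G_n$ with leaves of dimension less than $\dim G_{\lfloor n/2\rfloor}$ is homogeneous. This bound is asymptotic to $\frac14\dim G_n$.*

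The examples of Kerin and Shankar show that the positively curved alternative cannot be removed. The product of two of them shows that simplicity is needed. I do not classify the positively curved case. For simple groups, it is the part of Grove's problem that remains open.

**Remark.** Section 6 of [KS] also asserts the existence of Riemannian submersions from $SO(4n)$ onto the Stiefel manifold $V_3(\mathbb R^{4n-1})$ and onto a circle quotient of it. The first family would contradict Theorem A, but its construction contains an error. It uses an inclusion of the isotropy group $Sp(n-1)Sp(1)$ in $SO(4n-4)$, whereas the factor $Sp(1)$ rotates the remaining $\mathbb R^3$.

Replacing $Sp(n)Sp(1)$ by $Sp(n)$ gives a well-defined map $g\mapsto(Ie,Je,Ke)$, where $I,J,K$ are the $g$-conjugates of a fixed quaternionic structure and $e$ is a fixed unit vector. This map is not Riemannian. For $a,b\perp e,Ie,Je,Ke$, the functions $\langle Ie,a\rangle$ and $\langle Je,b\rangle$ have gradients $a\wedge Ie+Ia\wedge e$ and $b\wedge Je+Jb\wedge e$. Their inner product $\langle Ia,Jb\rangle$ is not constant on the fiber.

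**Outline.** Along a horizontal flat, the vertical distribution is spanned by Killing fields. In §3 we show that a weaker form of this property persists on all nearby translates of the flat, horizontal or not. For a closed flat this amounts to the rigidity of the trivial holomorphic bundle on a toric surface. We use Banach algebras because the flat need not be closed. The resulting trivializations agree where two flats meet. The lemmas of §4 then show, in §5, that they define a connection on the vertical bundle, as in the Ward correspondence [W]. This connection is flat, and its parallel sections are Killing fields.

## 2. Preliminaries

We use the following fact repeatedly.

**(F)** *The orthogonal complement of a proper subalgebra of $\mathfrak g$ generates $\mathfrak g$, and hence has trivial centralizer.*

Indeed, the subalgebra it generates is a nonzero ideal.

Identify $TG$ with $G\times\mathfrak g$ by left translation, and write $D_Yf(q)=\frac d{dt}\big|_0f(q\exp tY)$. Then $[D_Y,D_Z]=D_{[Y,Z]}$, and the bracket of vector fields $v,v'$ is $D_vv'-D_{v'}v+[v,v']$. The differential of $(u_1,u_2)\in G\times G$ is $\operatorname{Ad}_{u_2}$. An element $\xi=(a,b)$ of $\mathfrak d=\mathfrak g\oplus\mathfrak g$ defines the Killing field
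$$\xi|_q=\operatorname{Ad}_q^{-1}a-b.$$
A plane has zero curvature exactly when it is abelian. Inner products are extended complex bilinearly.

Let $\mathcal F$ be a Riemannian foliation with leaves of dimension $k<\dim G$, vertical bundle $\mathcal V$ and horizontal bundle $\mathcal H$. For $v\in\mathcal V_q$, define $L_v:\mathcal H_q\to\mathfrak g$ by
$$\langle L_vX,Y\rangle=\langle D_Yv,X\rangle,$$
using any vertical extension of $v$. Regard $\mathcal H$ as a submanifold of $TG$. Its tangent space is
$$T_{(q,X)}\mathcal H=\{(Y,X'):\ \langle v,X'\rangle+\langle L_vX,Y\rangle=0\ \text{ for all }v\in\mathcal V_q\}.\tag{2.1}$$

The canonical one-form $\lambda=\langle X,q^{-1}dq\rangle$ has differential
$$\omega\big((Y_1,X_1),(Y_2,X_2)\big)=\langle X_1,Y_2\rangle-\langle X_2,Y_1\rangle-\langle X,[Y_1,Y_2]\rangle.$$
By (2.1), the symplectic complement $\mathcal W$ of $T\mathcal H$ consists of the vectors
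$$w_v=(v,\,[X,v]-L_vX),\qquad v\in\mathcal V_q.$$
Involutivity of $\mathcal V$ says that $\omega(w_v,w_{v'})=0$. Thus $\mathcal W\subset T\mathcal H$, and $\mathcal W$ projects isomorphically onto $\mathcal V$.

The geodesic flow $\Phi_t(q,X)=(q\exp tX,X)$ preserves $\mathcal H$ and $\omega$, hence $\mathcal W$. The first component $J_v(t)$ of $d\Phi_t(w_v)$ is a *holonomy Jacobi field*. These fields trivialize $\mathcal V$ along the geodesic.

The next lemma is Tapp's boundedness of holonomy fields [T, Lemma 4.1], which extends a result of [M]. We include a proof that covers foliations.

**Lemma 1.** *For $v\in\mathcal V_q$ and $X\in\mathcal H_q$, the vector $L_vX$ is orthogonal to the centralizer of $X$.*

*Proof.* Let $Z$ be the component of $L_vX$ in the centralizer. Choose $t_j\to\infty$ with $\exp t_jX\to e$. Since
$$d\Phi_t(Y,X')=\Big(e^{-t\operatorname{ad}X}Y+\int_0^te^{-s\operatorname{ad}X}X'\,ds,\ X'\Big),$$
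we have $t_j^{-1}d\Phi_{t_j}(w_v)\to(-Z,0)$. So $(Z,0)\in T_{(q,X)}\mathcal H$, and (2.1) gives $|Z|^2=0$. ∎

The first assertion of the next lemma is proved for closed leaves in [LMR]. As there, we recover the mean curvature from focal distances.

**Lemma 2.** *The mean curvature of $\mathcal F$ is basic, and $\mathcal V$ is real analytic.*

*Proof.* Fix $X\in\mathcal H_q$. The holonomy fields and the Jacobi fields with $J(0)=0$, $J'(0)\in\mathcal H_q$ span a Lagrangian space of Jacobi fields. Choose a basis of it from orthonormal bases of $\mathcal V_q$ and $\mathcal H_q$, and let $\Delta(t)$ be its determinant in a parallel frame. Then $\Delta=\Delta^v\Delta^h$. Here $\Delta^v>0$ is the volume spanned by the holonomy fields, and $\Delta^h$ is a determinant of Jacobi fields in the local leaf spaces. In particular, $\Delta^h$ does not change when $X$ moves along a leaf as a basic field.

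The function $\Delta$ is a linear combination of functions $t^ne^{ict}$ with $c$ real. We claim that all its complex zeros are real. Diagonalize the Jacobi operator, with eigenvalues $c_i^2\geq0$. Suppose a complex field $J$ in the Lagrangian space vanishes at $t\notin\mathbb R$. Then
$$J_i(0)=-\frac{\tan c_it}{c_i}J_i'(0),$$
where the quotient means $t$ if $c_i=0$. The imaginary parts of these quotients all have the sign of $\operatorname{Im}t$. The Lagrangian condition makes $\langle J(0),\overline{J'(0)}\rangle$ real, so $J=0$.

Thus the functions $\Delta$ belonging to two values of a basic field on a leaf have the same zeros, with multiplicities. By Hadamard's theorem their ratio is $Ce^{bt}$. Reality gives $b\in\mathbb R$, and the form of $\Delta$ gives $b=0$. Hence $(\Delta^v)'(0)=-\langle H,X\rangle$ is constant along the leaf, where $H$ is the mean curvature vector.

It follows that the Laplacian of $G$ acts on local basic functions as an elliptic operator on the local leaf space, with no term of order zero. As in the construction of harmonic coordinates, this operator annihilates a system of local coordinates. Their pullbacks are harmonic on $G$, hence analytic, and they define $\mathcal F$ locally. ∎

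**Lemma 3.** *If $u\in G\times G$ preserves $\mathcal F$, fixes $q$, and acts trivially on $\mathcal H_q$, then $u$ acts trivially on $G$.*

*Proof.* The space $\mathfrak n=(1-\operatorname{Ad}_{u_2})\mathfrak g$ is the orthogonal complement of a subalgebra containing $\mathcal H_q$. Let $0\ne X\in\mathcal H_q$. The isometry $u$ fixes the geodesic $q\exp tX$ and maps holonomy fields along it to holonomy fields. So those starting in $\mathfrak n$ stay in $\mathfrak n$.

They form a Lagrangian family trivializing the parallel bundle $\mathfrak n$. This gives a symmetric solution of the Riccati equation on all of $\mathbb R$. Since the curvature is nonnegative, Riccati comparison forces the Jacobi operator to vanish on $\mathfrak n$. Thus $[X,\mathfrak n]=0$, and $\mathfrak n=0$ by (F). ∎

## 3. Vertical fields along nearby flats

Assume the hypothesis of Theorem B. After a translation, there is an abelian plane $\Pi\subset\mathcal H_e$. Let $\mathfrak l$ be its centralizer, let $\mathfrak m=\mathfrak l^\perp$, and let $S$ be the closure of $\exp\Pi$. Write
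$$\mathfrak m_{\mathbb C}=\bigoplus_\alpha\mathfrak g_\alpha,\qquad [Y,x]=i\alpha(Y)x\quad(Y\in\Pi,\ x\in\mathfrak g_\alpha),$$
where $\alpha\in\Pi^*$ runs over the nonzero weights. The lines $\ker\alpha$, of which there are at least two, cut $\Pi$ into closed *sectors*. The *faces* of a sector are the sector itself, its two boundary rays, and the origin.

Let $\mathfrak a\subset\mathfrak g$ be an abelian subspace. A *field along $q\exp\mathfrak a$* is a function $V:\mathfrak a\to\mathfrak g$, with $V(Y)$ regarded as a vector at $q\exp Y$. Call it *admissible* if
$$V(Y)=\sum_{\theta\in[0,1]}e^{-\theta\operatorname{ad}Y}x_\theta,\qquad x_\theta\in\mathfrak g,\quad\sum_\theta|x_\theta|<\infty.$$
Killing fields are admissible, with only $\theta=0,1$ occurring. By uniqueness of Fourier coefficients, $V$ determines the components of the $x_\theta$ orthogonal to the centralizer of $\mathfrak a$. We call these components the *coefficients* of $V$.

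**Proposition 4.** *There is a connected neighborhood $\Omega$ of $e$ such that the following hold for all $q,g\in\Omega$ and $v\in\mathcal V_q$.*

1. *There is a unique admissible vertical field $V$ along $q\exp(\operatorname{Ad}_g\Pi)$ with $V(0)=v$. Its coefficients depend smoothly on $(q,g,v)$ in the $\ell^1$ norm.*
2. *For each line $\mathfrak a\subset\operatorname{Ad}_g\Pi$, the restriction $V|_{\mathfrak a}$ is the only admissible vertical field along $q\exp\mathfrak a$ with initial value $v$.*

The proof takes five steps.

### Step 1. Flats along which Killing fields span the vertical bundle

Fix a sector $\sigma$ and a vector $X$ in its interior, so that the centralizer of $X$ is $\mathfrak l$. Introduce analytic coordinates on an open subset of $TG$ by
$$(h_1,h_2,Z)\longmapsto(h_1h_2^{-1},\operatorname{Ad}_{h_2}Z).$$
Here $h_1\in G$ is arbitrary, $h_2$ is the exponential of a small element of $\mathfrak m$, and $Z\in\mathfrak l$ is close to $X$. In these coordinates,
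$$\lambda=\langle Z,\ h_1^{-1}dh_1-h_2^{-1}dh_2\rangle.$$
The torus $S$ acts by $h_1\mapsto h_1s$ and preserves $\lambda$. Its generating vector fields are tangent to $\mathcal H$, by (2.1) and Lemma 1. Hence the action preserves $\mathcal H$ and $\mathcal W$.

For $z\in\mathcal H$ near $z_0=(e,X)$, write $h(z)=(h_1,h_2)$. Fix a basis $v_1,\dots,v_k$ of $\mathcal V_e$, and extend the vectors $w_{v_i}$ to an analytic frame $w_i$ of $\mathcal W$ near $z_0$. Put
$$\xi_i(z)=dh(w_i)\,h(z)^{-1}\in\mathfrak d.$$
The translate of $z$ by $s\in S$ has footpoint $h(z)\cdot s$, and the translate of $w_i$ projects to the value of $\xi_i(z)$ there. Therefore:

$$\text{The Killing fields }\xi_1(z),\dots,\xi_k(z)\text{ give a basis of }\mathcal V\text{ at every point of }h(z)\cdot S.\tag{3.1}$$

Write tangent vectors at $z_0$ in these coordinates as $(a,b,c)\in\mathfrak g\oplus\mathfrak m\oplus\mathfrak l$. Then
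$$\omega\big((a,b,c),(a',b',c')\big)=\langle c,a'\rangle-\langle c',a\rangle-\langle X,[a,a']-[b,b']\rangle.\tag{3.2}$$
The vector $w_v$ is given by $a-b=v$, $[X,a]=L_vX$ and $c=0$.

The elements $\xi_i(z_0)$ *do not depend on $X$ or $\sigma$*. Indeed, by Lemma 1 the linear map $L_v|_\Pi$ takes values in $\mathfrak m$, and its $\mathfrak g_\alpha$-component vanishes on $\ker\alpha$. So $L_v|_\Pi=[\,\cdot\,,a_v]$ for a single $a_v\in\mathfrak m$, and $a=a_v+v_{\mathfrak l}$.

### Step 2. Nondegeneracy over a Banach algebra

For $\chi\in\Pi^*$, put $e_\chi(Y)=e^{-i\chi(Y)}$. Let $\mathcal A$ be the Banach algebra of functions $\sum f_\chi e_\chi$ on $\Pi$ with finite norm $\sum|f_\chi|$. For a face $\tau$, let $\mathcal A_\tau$ be the closed subalgebra in which only frequencies $\chi$ that are nonnegative on $\tau$ occur. Define
$$\operatorname{ev}:\mathfrak d\otimes\mathcal A\to\mathfrak g\otimes\mathcal A,\qquad(\operatorname{ev}\xi)(Y)=\xi(Y)|_{\exp Y},$$
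and put
$$E_\tau=\operatorname{ev}(\mathfrak d\otimes\mathcal A_\tau)=(\mathfrak l\otimes\mathcal A_\tau)\oplus\bigoplus_\alpha\mathfrak g_\alpha\otimes(\mathcal A_\tau+e_\alpha\mathcal A_\tau).$$

In an element of $\bigcap_\sigma E_\sigma$, the $\mathfrak l$-component is constant. The frequencies of its $\mathfrak g_\alpha$-component satisfy $\chi\geq\min(0,\alpha)$ on $\Pi$, which means $\chi=\theta\alpha$ with $0\le\theta\le1$. Thus *$\bigcap_\sigma E_\sigma$ is the space of complex admissible fields*.

Return to the fixed sector $\sigma$, and write $\alpha>0$ if $\alpha(X)>0$. Let $M_\sigma$ multiply the $\mathfrak g_{-\alpha}$-component by $e_\alpha$ for each $\alpha>0$, and leave the other components unchanged. Then $M_\sigma E_\tau=\mathfrak g\otimes\mathcal A_\tau$ for every face $\tau$ of $\sigma$. The components of $M_\sigma\operatorname{ev}(a,b)$ are
$$a_{\mathfrak l}-b_{\mathfrak l},\qquad e_\alpha a_\alpha-b_\alpha,\qquad a_{-\alpha}-e_\alpha b_{-\alpha}\qquad(\alpha>0).$$

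**Claim.** *The $\mathcal A_\sigma$-linear map $\operatorname{ev}\circ\,dh$, with target $E_\sigma$, has a left inverse when restricted to $\mathcal W_{z_0}\otimes\mathcal A_\sigma$. It has a right inverse when restricted to $T_{z_0}\mathcal H\otimes\mathcal A_\sigma$.*

By Gelfand theory, it suffices to show that the corresponding matrices are injective, respectively surjective, at every character $\varphi$ of $\mathcal A_\sigma$. Their maximal minors then generate the unit ideal, which gives the inverses.

Put $s_\alpha=\varphi(e_\alpha)$ for $\alpha>0$, so that $|s_\alpha|\le1$. At $\varphi$, the map $M_\sigma\circ\operatorname{ev}\circ\,dh$ is a surjection $(T_{z_0}TG)_{\mathbb C}\to\mathfrak g_{\mathbb C}$ with kernel
$$\Lambda=\{(a,b,c):\ a_{\mathfrak l}=0,\ \ b_\alpha=s_\alpha a_\alpha,\ \ a_{-\alpha}=s_\alpha b_{-\alpha}\ \text{ for }\alpha>0\}.$$
By (3.2), $\Lambda$ is Lagrangian. Let $w=(a,b,0)\in\Lambda\cap\mathcal W_{\mathbb C}$. Since $\mathcal W$ is real and isotropic, $\omega(w,\bar w)=0$. By (3.2), this says
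$$\sum_{\alpha>0}\alpha(X)\,(1-|s_\alpha|^2)\,(|a_\alpha|^2+|b_{-\alpha}|^2)=0.$$
So $a$ and $b$ have components only in those $\mathfrak g_{\pm\alpha}$ with $|s_\alpha|=1$.

Any integer relation $\sum n_\alpha\alpha=0$ among these weights implies $\prod s_\alpha^{n_\alpha}=1$. By Kronecker's theorem, there is $s\in S$ such that $\operatorname{Ad}_s^{-1}=s_\alpha$ on each of these $\mathfrak g_\alpha$. The complex Killing field $(a,b)$ then vanishes at $s$, so $w=0$ by (3.1).

Thus $\Lambda\cap\mathcal W_{\mathbb C}=0$, which is the required injectivity. Taking symplectic complements shows that $\Lambda+(T_{z_0}\mathcal H)_{\mathbb C}$ is the whole space, which is the required surjectivity. This proves the claim.

### Step 3. Frames along arbitrary nearby flats

For $u=(u_1,u_2)\in G\times G$, call a function $V:\Pi\to\mathfrak g_{\mathbb C}$ *$u$-vertical* if $\operatorname{Ad}_{u_2}V(Y)$ lies in the complexified vertical space at $u\cdot\exp Y$ for every $Y$. Let $F_\tau(u)$ be the space of $u$-vertical elements of $E_\tau$.

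Use an analytic chart to identify $\mathcal H$ near $z_0$ with a neighborhood of $0$ in $T_{z_0}\mathcal H$. Then $\xi_i(z)$ and $\log(h(z)\exp\zeta)$, for $\zeta\in\mathfrak d$, are convergent power series. We may substitute small elements of $\mathcal A_\sigma$ for their variables. This gives a holomorphic map, defined near zero, between Banach spaces:
$$(T_{z_0}\mathcal H\otimes\mathcal A_\sigma)\oplus\ker\big(\operatorname{ev}|_{\mathfrak d\otimes\mathcal A_\sigma}\big)\longrightarrow\mathfrak d\otimes\mathcal A_\sigma,\qquad(z,\zeta)\longmapsto\log(h(z)\exp\zeta).$$
Its differential $(z,\zeta)\mapsto dh(z)+\zeta$ has a bounded right inverse by the claim. So the map has a holomorphic local section through zero.

Apply this section to the constant function $\log u$, for $u$ near $1$. We obtain $z_u$ and $\zeta_u$, depending analytically on $u$, such that
$$u=h(z_u(Y))\exp\zeta_u(Y)\quad\text{in }G_{\mathbb C}\times G_{\mathbb C},\qquad Y\in\Pi.$$
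Since $\zeta_u(Y)$ vanishes at $\exp Y$, we have $u\cdot\exp Y=h(z_u(Y))\cdot\exp Y$.

By Lemma 2, $\mathcal V$ extends holomorphically to a neighborhood of $G$ in $G_{\mathbb C}$. The verticality asserted in (3.1) therefore holds for small complex $z$ as well, uniformly on the compact torus $S$. Hence the $k$ functions
$$\operatorname{ev}\big(\operatorname{Ad}_u^{-1}\xi_i(z_u)\big)\in E_\sigma$$
are $u$-vertical. Let $\phi_\sigma(u)$ be the matrix with these columns. By Step 1, $\phi_\sigma(1)$ is independent of $\sigma$.

By the claim, $M_\sigma\phi_\sigma(u)$ has a left inverse over $\mathcal A_\sigma$ for $u=1$. It therefore has one, depending smoothly on $u$, for all $u$ near $1$. In particular, the columns of $\phi_\sigma(u)$ are a basis of the $u$-vertical vectors at every $Y$. Applying the left inverse to an element of $M_\sigma F_\tau(u)$ shows that
$$\phi_\sigma(u):\mathcal A_\tau^k\longrightarrow F_\tau(u)\quad\text{is an isomorphism for every face }\tau\text{ of }\sigma.\tag{3.3}$$

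### Step 4. Gluing the frames

Number the sectors cyclically as $\sigma_1,\dots,\sigma_n$, and put $r_j=\sigma_j\cap\sigma_{j+1}$. Consider the complex
$$\bigoplus_jF_{\sigma_j}(u)\xrightarrow{\ d_0(u)\ }\bigoplus_jF_{r_j}(u)\xrightarrow{\ d_1(u)\ }F_{\{0\}}(u),$$
where $d_0$ takes consecutive differences and $d_1$ takes the sum. The kernel of $d_0(u)$ is the space of complex admissible $u$-vertical fields. By (3.3), we may regard these maps as operators between fixed Banach spaces, depending smoothly on $u$.

For $u=1$, we obtain $k$ copies of the same complex with $\mathcal A_\tau$ in place of $F_\tau$. It splits according to the frequency $\chi$.

* For $\chi=0$ it is $\mathbb C^n\to\mathbb C^n\to\mathbb C$. The first map has one-dimensional kernel, its image is the kernel of the second, and the second is onto.
* For $\chi\neq0$, the rays on which $\chi\geq0$ form a consecutive run of some length $p$ with $1\le p<n$. We obtain the exact sequence $0\to\mathbb C^{p-1}\to\mathbb C^p\to\mathbb C\to0$.

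Only finitely many patterns occur, so splittings can be chosen with uniformly bounded norm. Thus $d_0(1)$ has $k$-dimensional kernel and image $\ker d_1(1)$. Moreover, $\ker d_1(1)$ has a closed complement $C$ on which $d_1(1)$ is an isomorphism.

Let $P$ be the projection onto $\ker d_1(1)$ along $C$. For $u$ near $1$, the map $d_1(u)$ is injective on $C$. So $P$ is injective on $\ker d_1(u)$, which contains the image of $d_0(u)$. Consequently
$$\ker d_0(u)=\ker Pd_0(u).$$
The operator $Pd_0(1)$ is onto $\ker d_1(1)$ and has $k$-dimensional kernel. The same therefore holds for $Pd_0(u)$, and its kernel varies smoothly with $u$.

We obtain a matrix $\phi(u)$, smooth in $u$ and with $\phi(1)=\phi_\sigma(1)$, whose columns are a basis of the complex admissible $u$-vertical fields. By continuity, $M_\sigma\phi(u)$ has a left inverse over $\mathcal A_\sigma$ for every sector $\sigma$. In particular, the columns are a basis of the $u$-vertical vectors at each $Y$.

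### Step 5. Uniqueness along lines

Let $0\ne Y\in\sigma$, and let $V$ be a complex admissible field on the line $\mathbb RY$ that is $u$-vertical there. Write $V(tY)=\phi(u)(tY)f(t)$ with $f(t)\in\mathbb C^k$.

Because $0\le\theta\le1$, the function $M_\sigma V$ is an absolutely convergent series in the exponentials $e^{-i\nu t}$ with $\nu\geq0$. The same is true of the left inverse of $M_\sigma\phi(u)$, restricted to the line. Hence it is true of $f$. Using the opposite sector $-\sigma$ shows that $f$ involves only $\nu\le0$. So $f$ is constant.

Finally, take $u=(qg,g)$, for which $u\cdot\exp Y=q\exp(\operatorname{Ad}_gY)$, and transport the fields by $\operatorname{Ad}_g$. This proves both parts of Proposition 4 for complex fields. Complex conjugation preserves admissibility and verticality, so by uniqueness a field with real initial value is real. ∎

## 4. Three lemmas on an abelian plane

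This section does not involve the foliation. Let $\Pi_1,\Pi_2,\dots$ be the distinct lines $\ker\alpha$. The centralizer of $\Pi_j$ has the form $\mathfrak l_j=\mathfrak l\oplus\mathfrak m_j$. Consideration of weights gives
$$\mathfrak m=\bigoplus_j\mathfrak m_j,\qquad[\mathfrak l,\mathfrak m_j]\subset\mathfrak m_j,\qquad[\mathfrak m_i,\mathfrak m_j]\subset\bigoplus_{h\ne i,j}\mathfrak m_h\quad(i\ne j).\tag{4.1}$$

By (F), the adjoint representation $\rho_j$ of $\mathfrak l_j$ on $\mathfrak l_j^\perp=\bigoplus_{i\ne j}\mathfrak m_i$ is faithful. So is the representation of $\mathfrak l$ on $\mathfrak m$. The algebra $\mathfrak l$ is its own normalizer, because $[\mathfrak g,\Pi]\subset\mathfrak m$.

Let $\Omega$ be any connected open neighborhood of $e$. By simplicity, the planes $\operatorname{Ad}_g\Pi$ with $g\in\Omega$ span $\mathfrak g$. Hence
$$\bigcap_{g\in\Omega}\operatorname{Ad}_g\mathfrak l=0.\tag{4.2}$$

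**Lemma 5.** *Suppose $\delta\in\operatorname{End}(\mathfrak m)$ preserves every $\mathfrak m_j$, and*
$$\delta[x,y]=[\delta x,y]+[x,\delta y]\qquad(x\in\mathfrak m_i,\ y\in\mathfrak m_j,\ i\ne j).$$
*Then $\delta=\operatorname{ad}l|_{\mathfrak m}$ for a unique $l\in\mathfrak l$.*

*Proof.* Let $\mathfrak s_j$ be the subalgebra generated by $\mathfrak m_j$. It is an ideal of $\mathfrak l_j$ contained in $[\mathfrak l_j,\mathfrak l_j]$, so it is semisimple.

The hypothesis says that $[\delta,\rho_j(x)]=\rho_j(\delta x)$ for $x\in\mathfrak m_j$. Since $\rho_j$ is faithful, commutation with $\delta$ defines a derivation of $\mathfrak s_j$ extending $\delta|_{\mathfrak m_j}$. Write it as $\operatorname{ad}l_j$ with $l_j\in\mathfrak s_j$. The element $l_j$ normalizes $\mathfrak m_j$, hence $\mathfrak l$, so $l_j\in\mathfrak l$.

For $z\in\mathfrak s_j\cap\mathfrak l$, we have $[\delta,\operatorname{ad}z]=\operatorname{ad}[l_j,z]$ on $\mathfrak m$. This holds on $\mathfrak l_j^\perp$ by construction, and on $\mathfrak m_j$ by the Jacobi identity. By (4.1), $\sum\mathfrak s_j$ is an ideal of $\mathfrak g$, so the spaces $\mathfrak s_j\cap\mathfrak l$ span $\mathfrak l$.

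Thus $\delta$ normalizes $\mathfrak l\subset\operatorname{End}(\mathfrak m)$. Extend $\delta$ to $\mathfrak l$ by $\operatorname{ad}(\delta z)=[\delta,\operatorname{ad}z]$. The extension satisfies the derivation identity whenever one argument lies in $\mathfrak l$. It does so on $\mathfrak m_j\times\mathfrak m_j$ because it agrees with $\operatorname{ad}l_j$ on $\mathfrak s_j$, and on the remaining pairs by hypothesis.

So the extension is a derivation $\operatorname{ad}l$ of $\mathfrak g$ that preserves $\mathfrak l$. Hence $l\in\mathfrak l$. Uniqueness follows from faithfulness. ∎

**Lemma 6.** *Let $\kappa:\Omega\to\mathfrak g$ be smooth, with $D_x\kappa(g)\in\operatorname{Ad}_g\mathfrak l_j$ whenever $x\in\mathfrak l_j$. Then there is a unique $x_*\in\mathfrak g$ such that $\kappa(g)-x_*\in\operatorname{Ad}_g\mathfrak l$ for all $g\in\Omega$.*

*Proof.* Put $\eta x=\operatorname{Ad}_g^{-1}D_x\kappa$, so that $\eta(\mathfrak l_j)\subset\mathfrak l_j$. The identity $[D_x,D_y]=D_{[x,y]}$ gives
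$$[\eta x,y]+[x,\eta y]-\eta[x,y]=D_y(\eta x)-D_x(\eta y).\tag{4.3}$$
Take $x\in\mathfrak m_i$ and $y\in\mathfrak m_j$ with $i\ne j$, and project onto $\bigoplus_{h\ne i,j}\mathfrak m_h$. The right side disappears, and we find that the $\mathfrak m$-component of $\eta|_{\mathfrak m}$ satisfies the hypothesis of Lemma 5. It therefore equals $\operatorname{ad}l(g)$ for a smooth function $l:\Omega\to\mathfrak l$.

Replace $\kappa(g)$ by $\kappa(g)+\operatorname{Ad}_gl(g)$. This adds $[x,l]+D_xl$ to $\eta x$, so now $\eta(\mathfrak m)\subset\mathfrak l$. The $\mathfrak m_j$-component of (4.3) becomes $[\eta x,y]=0$. Thus $\rho_i(\eta x)=0$, and $\eta x=0$.

Hence $D_x\kappa=0$ for all $x\in\mathfrak m$. Since $\mathfrak m$ generates $\mathfrak g$, the modified $\kappa$ is constant. Uniqueness follows from (4.2). ∎

**Lemma 7.** *If $\beta\in\operatorname{End}(\mathfrak g)$ maps $\operatorname{Ad}_g\Pi$ into $\operatorname{Ad}_g\mathfrak l$ for every $g\in\Omega$, then $\beta$ is a scalar.*

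*Proof.* Let $\delta$ be the $\mathfrak m$-component of $\beta|_{\mathfrak m}$. Differentiating the hypothesis at $g=e$ gives
$$\delta\circ\operatorname{ad}Y=\operatorname{ad}(\beta Y)\quad\text{on }\mathfrak m,\qquad Y\in\Pi.\tag{4.4}$$
Taking $Y$ generic shows that $\delta$ preserves each $\mathfrak g_\alpha$. It also expresses $\delta$ as a product of two commuting skew-symmetric maps, so $\delta$ is symmetric.

Let $x\in\mathfrak g_\alpha$ and $y\in\mathfrak g_\gamma$, with $\alpha,\gamma$ linearly independent. Since $\operatorname{ad}(\beta Y)$ is a derivation, (4.4) gives
$$(\alpha+\gamma)(Y)\,\delta[x,y]=\alpha(Y)[\delta x,y]+\gamma(Y)[x,\delta y]\qquad(Y\in\Pi).$$
Therefore $\delta[x,y]=[\delta x,y]=[x,\delta y]$.

So if $x\in\mathfrak m_j$ is an eigenvector of $\delta$ with eigenvalue $\mu$, then $\rho_j(x)$ preserves the $\mu$-eigenspace in $\mathfrak l_j^\perp$ and annihilates the other eigenspaces. It follows that eigenvectors with different eigenvalues commute. For vectors in different $\mathfrak m_j$ this is immediate, and for vectors in the same $\mathfrak m_j$ it follows from the faithfulness of $\rho_j$.

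The eigenspaces of $\delta$ thus generate commuting ideals of $\mathfrak g$. By simplicity, $\delta$ is a scalar $\mu$, and (4.4) gives $\beta=\mu$ on $\Pi$. Likewise, $\beta$ is a scalar $\mu(g)$ on each $\operatorname{Ad}_g\Pi$. The continuous function $\mu(g)$ takes values among the eigenvalues of $\beta$, so it is constant. These planes span $\mathfrak g$, which proves the lemma. ∎

## 5. Construction of the Killing fields

**Proposition 8.** *Under the hypothesis of Theorem B, Killing fields from $\mathfrak d$ frame $\mathcal V$ on a nonempty open set.*

*Proof.* Take $\Omega$ from Proposition 4, and call the fields it provides *canonical*.

**The coefficients are independent of the flat.** Fix $q\in\Omega$ and $v\in\mathcal V_q$. Let $\kappa_\theta(g)\in\operatorname{Ad}_g\mathfrak m$ be the coefficients of the canonical field along $q\exp(\operatorname{Ad}_g\Pi)$ with initial value $v$.

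If $h=\exp x$ with $x\in\mathfrak l_j$ small, the planes $\operatorname{Ad}_g\Pi$ and $\operatorname{Ad}_{gh}\Pi$ share the line $\operatorname{Ad}_g\Pi_j$. The two canonical fields agree on this line, by Proposition 4(2). Hence
$$\kappa_\theta(gh)-\kappa_\theta(g)\in\operatorname{Ad}_g\mathfrak l_j.$$
Lemma 6 gives a unique vector $x_\theta v\in\mathfrak g$ whose component in $\operatorname{Ad}_g\mathfrak m$ is $\kappa_\theta(g)$ for all $g\in\Omega$.

By (4.2), $x_\theta v$ is recovered from finitely many of these components by a fixed linear map. So the $x_\theta:\mathcal V\to\mathfrak g$ are smooth linear bundle maps over $\Omega$, and the family $(x_\theta)$ is smooth in the $\ell^1$ norm. Also by (4.2),
$$\sum_\theta x_\theta v=v.$$
Every canonical field through $v$ is therefore given by the single formula
$$V(Y)=\sum_\theta e^{-\theta\operatorname{ad}Y}x_\theta v.\tag{5.1}$$

**The connection.** On the trivial bundle with fiber $\mathfrak g$, put $\nabla^\theta_Y=D_Y+\theta\operatorname{ad}Y$. This connection has curvature
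$$R^\theta(Y,Z)=(\theta^2-\theta)\operatorname{ad}[Y,Z].$$
For a section $v$ of $\mathcal V$, define
$$\nabla_Yv=\sum_\theta\nabla_Y^\theta(x_\theta v).$$
If $Y\in\operatorname{Ad}_g\Pi$, then (5.1) shows that $\nabla_Yv$ at $q$ is the derivative at $t=0$ of $v(q\exp tY)-V(tY)$. This is a vertical field vanishing at $t=0$, so its derivative is vertical. Such vectors $Y$ span $\mathfrak g$. Thus $\nabla$ is a connection on $\mathcal V|_\Omega$.

Admissibility is preserved when the origin is moved within a flat. By uniqueness, a canonical field is therefore also canonical with respect to nearby points of its flat. This has two consequences.

First, canonical fields are $\nabla$-parallel near $q$. So the curvature $R$ of $\nabla$ vanishes on each plane $\operatorname{Ad}_g\Pi$.

Second, for $Y\in\operatorname{Ad}_g\Pi$ and small $t$,
$$x_\theta V(tY)\equiv e^{-\theta t\operatorname{ad}Y}x_\theta v\pmod{\operatorname{Ad}_g\mathfrak l}.$$
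Differentiating shows that $\nabla_Y^\theta(x_\theta v)-x_\theta\nabla_Yv$ lies in $\operatorname{Ad}_g\mathfrak l$. This expression is tensorial in $v$ and linear in $Y\in\mathfrak g$. By Lemma 7, there are smooth sections $\mu_\theta$ of $\mathcal V^*$ such that
$$\nabla_Y^\theta(x_\theta v)=x_\theta\nabla_Yv+\mu_\theta(v)Y\qquad(Y\in\mathfrak g).\tag{5.2}$$
Summing over $\theta$ gives $\sum_\theta\mu_\theta=0$.

**Flatness.** Differentiate (5.2) and antisymmetrize. The result is
$$(\theta^2-\theta)\big[[Y,Z],x_\theta v\big]=x_\theta R(Y,Z)v+(\nabla_Y\mu_\theta)(v)Z-(\nabla_Z\mu_\theta)(v)Y+(2\theta-1)\mu_\theta(v)[Y,Z].\tag{5.3}$$
Taking $Y,Z$ to be a basis of $\operatorname{Ad}_g\Pi$ gives $\nabla_Y\mu_\theta=\nabla_Z\mu_\theta=0$. Hence $\nabla\mu_\theta=0$.

Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, equation (5.3) now shows that $x_\theta(\mathcal V_q)$ contains the image of
$$(\theta^2-\theta)\operatorname{ad}(x_\theta v)+(2\theta-1)\mu_\theta(v)\operatorname{Id}.\tag{5.4}$$
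A skew-symmetric operator plus a nonzero real scalar is invertible, whereas $\dim x_\theta(\mathcal V_q)\le k<\dim\mathfrak g$. So $\mu_\theta=0$ for $\theta\ne\frac12$. Since $\sum\mu_\theta=0$, also $\mu_{1/2}=0$.

For $0<\theta<1$, (5.4) then says that $x_\theta(\mathcal V_q)$ is an ideal of $\mathfrak g$. It is proper, so $x_\theta=0$.

We are left with $v=x_0v+x_1v$. By (5.2), the injective map $(x_0,x_1)$ intertwines $\nabla$ with the flat connection $\nabla^0\oplus\nabla^1$. Thus $\nabla$ is flat. For a local parallel section $v$, the function $x_0v$ is constant, and $x_1v=\operatorname{Ad}_q^{-1}a$ for a constant $a$. So $v$ is a Killing field from $\mathfrak d$. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Let $\mathfrak u\subset\mathfrak d$ be the subalgebra of Killing fields that are everywhere vertical. By Lemma 2, it contains the fields of Proposition 8, so $\dim\mathfrak u\geq k$.

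Suppose $\xi\in\mathfrak u$ vanishes at $q$. Its flow fixes $q$, preserves $\mathcal F$, and acts trivially on the local leaf space at $q$, hence on $\mathcal H_q$. By Lemma 3, $\xi=0$.

Thus evaluation $\mathfrak u\to\mathcal V_q$ is an isomorphism at every point. The connected subgroup with Lie algebra $\mathfrak u$ acts locally freely, and its orbits are the leaves. ∎

**Proof of Theorem A.** By O'Neill's formula, $B$ is nonnegatively curved, and a zero-curvature plane in $B$ lifts to a horizontal zero-curvature plane in $G$. If such a plane exists, Theorem B shows that the fibers are the orbits of the connected group $U$ with Lie algebra $\mathfrak u$.

This group is the identity component of $\{u\in G\times G:\pi\circ u=\pi\}$, so it is closed. An element of $U$ fixing a point acts trivially on the horizontal space there. By Lemma 3, it acts trivially on $G$. Hence $\pi$ is a biquotient projection. ∎

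**Proof of Corollary C.** If $M$ is a simple Lie group, this is Theorem A. Otherwise $M=G/K$, where $G$ is simple, $K$ is connected, and $\mathfrak k$ is a nonzero maximal subalgebra of $\mathfrak g$. Suppose $B$ has a zero-curvature plane. Apply Theorem A to $G\to M\to B$, with $U$ and $\mathfrak u$ as above.

The subalgebra $\mathfrak u\cap(0\oplus\mathfrak g)$ contains $0\oplus\mathfrak k$ and is not $0\oplus\mathfrak g$, so it equals $0\oplus\mathfrak k$. The second projection of $\mathfrak u$ normalizes $\mathfrak k$, so it equals $\mathfrak k$. Thus $U=H\times K$ for a closed connected subgroup $H\subset G$.

The fibers in $M$ are the $H$-orbits. If $h\in H$ fixes a point of $M$, then some $(h,h')\in U$ fixes a point of $G$ and hence acts trivially. So $h$ acts trivially on $M$. ∎

**Proof of Corollary D.** The Lie algebra of $G_n$ contains two commuting block-diagonal copies of the Lie algebra of $G_{\lfloor n/2\rfloor}$. Each has dimension greater than $k$, so each meets $\mathcal H_e$ nontrivially. This gives a horizontal abelian plane, and Theorem B applies. ∎
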